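\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\A}{\mathcal{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}{\langle y,z\rangle}
\DeclareMathOperator{\dist}{dist}

\title{Payment Computation with Polynomial Communication\\ in Every Domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f$ be an implementable social choice function for $n$ players, with deterministic communication complexity $cc(f)$. Dobzinski and Ron, and independently Rubinstein, Saxena, Thomas, Weinberg, and Zhao [STOC'21], showed that computing payments that make $f$ truthful may take $\exp(cc(f))$ bits. Polynomial upper bounds have been known only for special functions and special domains.

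We prove that the exponential gap disappears, for \emph{every} $f$, once a small incentive to lie is tolerated. There is a deterministic, individually rational mechanism with $O(n^3\cdot cc^2(f)/\eps^5)$ bits of communication that always outputs $f$, and in which no player can gain more than an $\eps$ fraction of his value by lying. The bound does not depend on the domain or on the number of alternatives.

We also show that \emph{exactly} truthful payments can always be computed with $poly(n,|\A|)\cdot cc^2(f)$ bits, where $\A$ is the set of alternatives. A polynomial bound was previously known only for single parameter domains and under uniqueness of payments. In fact, $|\A|$ can be replaced by the dimension of any linear space of menus that implements $f$.

The quadratic dependence on $cc(f)$ is optimal in both theorems, and a polynomial dependence on $1/\eps$ and on $|\A|$ is necessary. Finally, we show that randomization, which makes payments cheap in convex domains, does not do so in general: truthfulness in expectation may cost $\Omega(2^{cc(f)})$ bits, and nearly exponentially many bits even if the mechanism may output a wrong alternative with probability $1/3$.
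\end{abstract}

\section{Introduction}

Consider $n$ players and a set $\A$ of alternatives. The private type of player $i$ is a valuation $v_i\colon\A\to\R_{\ge0}$, taken from a known domain $V_i$. A social choice function $f\colon V_1\times\cdots\times V_n\to\A$ is \emph{implementable} if it can be coupled with payments under which no player ever gains by misreporting. Much of algorithmic mechanism design consists of finding an efficient algorithm for an implementable $f$, and takes the payments for granted. When is this justified?

Fadel and Segal \cite{fs} made the question precise. They compared $cc(f)$, the communication needed to compute $f$, with $cc_{IC}(f)$, the communication needed to compute $f$ together with truthful payments. They proved that $cc_{IC}(f)\le 2^{cc(f)}-1$. They also showed that the overhead is small when the values have fixed precision and either $f$ maximizes the welfare or there are only two players. Babaioff, Blumrosen, Naor, and Schapira \cite{bbns} exhibited an overhead that is linear in $n$ for normalized payments. The worst case was settled by Dobzinski and Ron \cite{dr} and by Rubinstein, Saxena, Thomas, Weinberg, and Zhao \cite{rstwz}: the gap can be exponential. With three players this happens even when the payments are short numbers \cite{dr}, so the difficulty is not only one of writing them down.

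The known ways around this barrier rely on the structure of the domain. In single parameter and in convex domains the payments are given by an integral, and sampling the integrand yields a cheap mechanism that is truthful in expectation \cite{bks,dr}. Deterministically, Dobzinski and Ron prove that $cc_{IC}(f)\le poly(n,|\A|,cc(f))$ if the domain is single parameter or if $f$ determines its payments up to a constant. For a general multi-parameter function no subexponential bound was known, even for approximate truthfulness and even for a constant number of alternatives. This is a real restriction, since domains of finite precision are not convex and usually do not have unique payments.

In this paper we give polynomial upper bounds that hold in every domain.

\subsection*{Our Results I: An Approximation Scheme for Payments}

Call a mechanism \emph{$\eps$-truthful} if, on every profile, no player can increase his profit by more than $\eps$ times his value for the chosen alternative. Our main result (Section \ref{sec-approx}) is that payment computation has a fully polynomial approximation scheme.

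\vspace{0.1in}\noindent\textbf{Theorem: } For every implementable $f$ and every $\eps\in(0,1]$, there is a deterministic $\eps$-truthful mechanism for $f$ that uses $O(n^3\cdot cc^2(f)/\eps^5)$ bits. Its payments are non-negative and individually rational.

\vspace{0.1in}\noindent The mechanism outputs $f$ itself on every profile. The number of alternatives may be exponential in $cc(f)$, and the values may be unbounded. Thus, every exponential gap between $cc(f)$ and $cc_{IC}(f)$, including those of \cite{dr,rstwz}, is the cost of eliminating gains that are an exponentially small fraction of the value. The proof also gives exact truthfulness for functions whose incentives can be made strict by an inverse polynomial margin, and it gives nearly optimal payments for functions that are not implementable at all (Corollary \ref{cor-margin}).

It is natural to try to approximate some fixed truthful payment rule. The standard rule, due to Rochet \cite{rochet}, charges shortest path distances in a graph whose edges depend on the types of the other players. However, deciding whether this graph has even one short edge is an instance of set disjointness. There is also a second obstacle. Each execution of the mechanism computes the price of one alternative only, and it must be consistent with the prices that exponentially many other executions would have produced.

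We therefore never look for a short path. Instead, the players try to \emph{refute} all short paths, and the price is the length at which refuting starts to be difficult. A player refutes a path by exhibiting a few rectangles that contain his type and are incompatible with the path. This kind of evidence goes back to Aho, Ullman, and Yannakakis \cite{auy}. Its multi-party form appears in \cite{df} and is applied to payments in \cite{dr}, where uniqueness of payments is what makes different executions agree. Our new ingredient is a fractional measure of the difficulty of refuting, which can be compared across executions. It lets us construct about $1/\eps$ menus, each of which satisfies the incentive constraints \emph{with respect to the previous one}. None of these menus has to be close to truthful, but their average is.

\subsection*{Our Results II: Exact Payments}

Next we insist on exact truthfulness (Section \ref{sec-exact}). Say that $f$ has \emph{price dimension} at most $D$ if, for each player, $f$ can be implemented by menus that belong to one linear space of dimension at most $D$.

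\vspace{0.1in}\noindent\textbf{Theorem: } If $f$ has price dimension at most $D$, then $cc_{IC}(f)\le poly(n,D)\cdot cc^2(f)$. In particular, $cc_{IC}(f)\le poly(n,|\A|)\cdot cc^2(f)$ for every implementable $f$.

\vspace{0.1in}\noindent This removes the uniqueness assumption from the theorem of Dobzinski and Ron. It also covers settings with exponentially many alternatives. For example, if an allocation rule for $m$ items can be implemented by item prices, then such prices can be found with $poly(n,m,cc(f))$ bits.

Our protocol computes an entire truthful menu. Unlike the menu reconstruction theorem of \cite{dob16}, it is not given a procedure for computing a single price. It also never decides which alternatives are reachable, a task that can be exponentially hard even with four alternatives \cite{dr}. The players simply discard incentive constraints that do not apply to their types, until the remaining constraints have a common solution.

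\subsection*{Our Results III: Impossibilities}

In convex domains, the relaxation that makes payments cheap is truthfulness in expectation. We show that it fails in general (Section \ref{sec-lower}).

\vspace{0.1in}\noindent\textbf{Theorem: } For every $N$, there is an implementable $f$ for three players, with $O(N)$ alternatives and with all values in $\{0,1\}$, such that $cc(f)\le\log N+7$ but every truthful-in-expectation mechanism for $f$ uses at least $N/2$ bits. The same holds if the players may gain $1/(4N+4)$ by lying.

\vspace{0.1in}\noindent Hence the dependence on $1/\eps$ and on $|\A|$ in our algorithms cannot be made subpolynomial. One might instead keep the incentives exact and let the \emph{allocation} err, as is done in \cite{bks}. This fails as well.

\vspace{0.1in}\noindent\textbf{Theorem: } There are implementable functions $f$ for three players, with $cc(f)$ arbitrarily large, such that every truthful-in-expectation mechanism that agrees with $f$ with probability $2/3$ uses $2^{\Omega(cc(f)/\log cc(f))}$ bits.

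\vspace{0.1in}\noindent The proof encodes the sum-check protocol \cite{lfkn} in the incentive constraints of one player. We end with a construction with two alternatives. It shows that the factor $cc^2(f)$ is optimal in both of our algorithms, and that $cc(f)$ cannot be replaced by the randomized communication complexity of $f$.

All of our results concern communication and ex-post incentives, as in \cite{fs,dr}. We do not bound the local computation of the players, and we do not determine the best exponents of $n$, $1/\eps$, and $D$.

\section{Preliminaries}\label{sec-prelim}

\paragraph{Truthfulness}
A mechanism for $f$ adds a payment function $P_i\colon V_1\times\cdots\times V_n\to\R$ for each player. The \emph{gain} of player $i$ from reporting $v_i'$ at the profile $v$ is
\[
\big[v_i(f(v_i',v_{-i}))-P_i(v_i',v_{-i})\big]-\big[v_i(f(v))-P_i(v)\big].
\]
The mechanism is \emph{truthful} if the gain is always at most $0$, and it is \emph{$\eps$-truthful} if the gain is always at most $\eps\cdot v_i(f(v))$. It has \emph{regret $\delta$} if the gain is always at most $\delta$. Thus, for values in $[0,1]$, an $\eps$-truthful mechanism has regret $\eps$. We assume throughout that values are non-negative.\footnote{Otherwise, subtract from each valuation its minimum over the range of $f$. Our algorithms do not require distinct types to have distinct valuations.} Logarithms are in base $2$.

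\paragraph{Communication Complexity}
We use the number-in-hand model with a shared blackboard. A protocol is a binary tree, its cost is its depth, and its output is written at the leaf that it reaches. We denote by $cc(f)$ the least cost of a deterministic protocol for $f$, and by $cc_{IC}(f)$ the least cost of a deterministic protocol for a truthful mechanism for $f$. To avoid trivialities, $n\ge2$ and $1\le cc(f)<\infty$.

\paragraph{Leaves and Menus}
In Sections \ref{sec-approx} and \ref{sec-exact} we fix a protocol $\pi$ for $f$ of cost $c=cc(f)$ in which every leaf is reached by some profile. We also discard the alternatives outside the range of $f$. The profiles that reach a leaf $L$ form a rectangle $L_1\times\cdots\times L_n$, and we denote the alternative written at $L$ by $a_L$.

Fix a player $i$ and the types $v_{-i}$ of the others. A leaf $L$ is \emph{active} if $v_q\in L_q$ for all $q\ne i$. The sets $L_i$ of the active leaves partition $V_i$. An alternative is \emph{reachable} if it is written at some active leaf. Define
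\begin{equation}\label{eq-wh}
w(L,b)=\inf_{v_i\in L_i}\big(v_i(a_L)-v_i(b)\big),\qquad h(L)=\inf_{v_i\in L_i}v_i(a_L).
\end{equation}
These quantities do not depend on $v_{-i}$, so all players know them. A \emph{menu} is a vector $p\in\R^{\A}$. It is \emph{truthful for $v_{-i}$} if
\begin{equation}\label{eq-menu}
p(a_L)\le p(b)+w(L,b)\qquad\text{for every active $L$ and every reachable $b$.}
\end{equation}
In words, at the prices $p$ every type of player $i$ weakly prefers the alternative that $f$ gives him to every other reachable alternative.

\begin{lemma}\label{lem-tax}
If $f$ is implementable, then every $v_{-i}$ has a truthful menu $p$ that also satisfies
\begin{equation}\label{eq-ir}
0\le p(a_L)\le h(L)\qquad\text{for every active $L$.}
\end{equation}
\end{lemma}
\begin{proof}
In a truthful mechanism, two types of player $i$ that receive the same alternative pay the same amount. This defines prices for the reachable alternatives, and they satisfy (\ref{eq-menu}). Shift them so that the cheapest reachable alternative $b$ has price $0$. Since values are non-negative, $0\le p(a_L)\le w(L,b)\le h(L)$.
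\end{proof}

\begin{remark}
Our mechanisms first run $\pi$. Then, for each $i$, the players other than $i$ compute his payment from the chosen alternative and their own types. Whatever player $i$ does during $\pi$, it ends at an active leaf, and nothing that he says afterwards affects his profit. Hence an arbitrary deviation from the protocol is no better than a misreport.
\end{remark}

\section{The Cost of Approximate Payment Computation is Polynomial}\label{sec-approx}

\begin{theorem}\label{thm-main}
Let $f$ be an implementable social choice function and let $\eps\in(0,1]$. There is a deterministic $\eps$-truthful mechanism for $f$ that uses $O(n^3\cdot cc^2(f)/\eps^5)$ bits and satisfies $0\le P_i(v)\le v_i(f(v))$ for every $i$ and $v$.
\end{theorem}

We derive the theorem from a proposition that does not depend on the particular definition of $w$ and $h$. Fix a player $i$, and consider arbitrary publicly known numbers $w(L,b)\in\R\cup\{-\infty\}$ and $h(L)\in\R$. We say that $(w,h)$ is \emph{solvable} if for every $v_{-i}$ some menu satisfies (\ref{eq-menu}) and (\ref{eq-ir}).

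\begin{proposition}\label{prop-main}
Let $(w,h)$ be solvable and let $\ell\ge1$ be an integer. For every $a\in\A$ there is a deterministic protocol of cost $O(n^2c^2\ell^5)$ among the players other than $i$, such that the outputs $\bar p(a)$ of these protocols satisfy the following. For every $v_{-i}$, every active $L$, and every reachable $b$:
\[
0\le\bar p(a_L)\le h(L)\qquad\text{and}\qquad \bar p(a_L)\le\bar p(b)+w(L,b)+\frac{h(L)}{\ell}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm-main}]
By Lemma \ref{lem-tax}, the pair $(w,h)$ in (\ref{eq-wh}) is solvable. Let $\ell=\lceil1/\eps\rceil$. The players run $\pi$ and reach a leaf $L$. For each $i$, the others run the protocol of Proposition \ref{prop-main} for $a_L$, and player $i$ pays $\bar p(a_L)$. This payment lies between $0$ and $h(L)\le v_i(a_L)$. A misreport leads to a reachable alternative $b$ and to the payment $\bar p(b)$, so its gain is
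\[
\bar p(a_L)-\bar p(b)-\big(v_i(a_L)-v_i(b)\big)\le\bar p(a_L)-\bar p(b)-w(L,b)\le\frac{h(L)}\ell\le\eps\cdot v_i(a_L).
\]
The total communication is $c+n\cdot O(n^2c^2\ell^5)$ bits.
\end{proof}

\subsection{Chains and Refutations}

We begin the proof of Proposition \ref{prop-main} by describing the upper bounds on the price of an alternative. A \emph{chain for $a$} is a sequence of leaves $C=(L^1,\ldots,L^t)$, where $t\ge1$ and $a_{L^1}=a$. Its \emph{bound} is
\[
U(C)=\sum_{s=1}^{t-1}w(L^s,a_{L^{s+1}})+h(L^t)\ \in\ \R\cup\{-\infty\}.
\]
If all the leaves of $C$ are active, then summing the inequalities along $C$ shows that every solution $p$ of (\ref{eq-menu}) and (\ref{eq-ir}) has $0\le p(a)\le U(C)$. If $C$ is a chain for $b$, we write $L\circ C$ for the chain for $a_L$ that is obtained by putting $L$ in front of $C$. Its bound is $w(L,b)+U(C)$.

A \emph{statement} is a pair $(q,S)$, where $q\ne i$ is a player and $S$ is a possibly empty set of leaves. It is \emph{true} if $v_q\in L_q$ for every $L\in S$. It \emph{refutes} the chain $C$ if
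\[
\bigcap_{L\in S\cup C}L_q=\varnothing .
\]
Player $q$ knows which of his statements are true, and everyone knows which chains a statement refutes.

\begin{claim}\label{clm-refute}
The following hold for every $v_{-i}$:
\begin{enumerate}
\item If $U(C)<0$, then $C$ is refuted by one of the $n-1$ true statements $(q,\varnothing)$.
\item If $L$ is active, then no true statement refutes the chain $(L)$.
\item If $L$ is active and the true statement $(q,S)$ refutes $L\circ C$, then $(q,S\cup\{L\})$ is true and refutes $C$.
\end{enumerate}
\end{claim}
\begin{proof}
Suppose that no $(q,\varnothing)$ refutes $C$. Then each player $q\ne i$ has a type in $\bigcap_{L\in C}L_q$. For these types all the leaves of $C$ are active, so solvability gives $U(C)\ge0$. For the second part, if $(q,S)$ is true then the intersection over $S\cup\{L\}$ contains $v_q$. For the third part, $v_q\in L_q$, and the two refutations concern the same intersection.
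\end{proof}

The third part moves a leaf from the chain to the statement. We introduce levels that keep track of this move. For $j\in\{1,\ldots,\ell+1\}$, a \emph{$j$-chain} is a chain of at most $j$ leaves, and a \emph{$j$-statement} is a statement with $|S|\le\ell+1-j$.

\begin{definition}
Given $v_{-i}$, a family of chains is \emph{$(j,\tau)$-refutable} if there is a probability distribution over true $j$-statements under which each chain in the family is refuted with probability at least $\tau$.
\end{definition}

We use the thresholds
\[
\tau_j=\frac{(1-\eta)^{2(\ell+2-j)}}{n-1}\quad(1\le j\le\ell+2),\qquad\text{where }\eta=\frac1{4(\ell+1)}.
\]
Note that $\tau_j=(1-\eta)^2\tau_{j+1}$ and that $\frac1{2(n-1)}\le\tau_j\le\frac1{n-1}$.

\subsection{Finding Where Refutation Fails}

The next lemma finds a price at which the chains for $a$ stop being refutable, up to the small gap between two consecutive thresholds. The protocol uses multiplicative weights in the manner of boosting \cite{freund}, which is also a standard tool in distributed learning \cite{bbfm}.

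\begin{lemma}\label{lem-mw}
For every $a\in\A$ and $j\in\{1,\ldots,\ell+1\}$, there is a deterministic protocol of cost $O(n^2c^2\ell^4)$ among the players other than $i$ whose output $p_j(a)\in\R\cup\{\pm\infty\}$ satisfies:
\begin{enumerate}
\item[(A)] The family of $j$-chains for $a$ with $U(C)<p_j(a)$ is $(j,\tau_j)$-refutable.
\item[(B)] If $p_j(a)<\infty$, then the family of $j$-chains for $a$ with $U(C)\le p_j(a)$ is not $(j,\tau_{j+1})$-refutable.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $C_1,\ldots,C_M$ be the $j$-chains for $a$, in an agreed order of non-decreasing bounds. We have $1\le M\le(2^c+1)^{\ell+1}$. Write $\tau=\tau_{j+1}$. The players maintain a weight for each chain, initially $1$, and an index $m$, initially $M$.

Given the current weights, call an index $r\in\{0,\ldots,M\}$ \emph{good} if some true $j$-statement refutes at least a $\tau$ fraction of $C_1,\ldots,C_r$, counted by weight. Such a statement is a \emph{witness} for $r$. The index $0$ is always good. An index can be tested with $n-1$ bits, by having each player say whether he has a witness.

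The protocol repeats the following steps $T=\lceil(1+\ln M)/(\eta^2\tau)\rceil$ times.
\begin{enumerate}
\item If $m$ is not good, find an index $r<m$ such that $r$ is good and $r+1$ is not, and set $m\gets r$. This is done by a binary search that keeps a good left endpoint and a right endpoint that is not good, so it does not require monotonicity.
\item The first player who has a witness for $m$ announces one.
\item The weight of every chain that this statement refutes is multiplied by $1-\eta$.
\end{enumerate}
The output is $p_j(a)=U(C_{m+1})$ if the final $m$ is less than $M$, and $p_j(a)=\infty$ otherwise.

\paragraph{Correctness.}
We first prove (B), so suppose that the final $m$ is less than $M$. When $m$ received its final value, $m+1$ was not good. If some distribution over true $j$-statements refuted each of $C_1,\ldots,C_{m+1}$ with probability at least $\tau$, then by averaging one of its statements would have been a witness for $m+1$ at that time. So these chains are not $(j,\tau)$-refutable, and all of them have bound at most $p_j(a)$.

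For (A), consider the total weight of $C_1,\ldots,C_m$. It starts at $M$, the first step does not increase it, and the third step multiplies it by at most $1-\eta\tau$. Hence, if a chain in the final prefix was refuted in $\kappa$ of the rounds, then $(1-\eta)^\kappa\le Me^{-\eta\tau T}$. Since $-\ln(1-\eta)\le\eta/(1-\eta)$ and $\ln M\le\eta^2\tau T$,
\[
\frac{\kappa\eta}{1-\eta}\ge\eta\tau T-\ln M\ge\eta(1-\eta)\tau T .
\]
Thus $\kappa\ge(1-\eta)^2\tau T=\tau_jT$. The statement announced in a uniformly random round therefore refutes each chain of the final prefix with probability at least $\tau_j$. Every $j$-chain for $a$ with $U(C)<p_j(a)$ belongs to this prefix.

\paragraph{Communication.}
There are $T=O(nc\ell^3)$ rounds. Each consists of $O(c\ell)$ tests of $n-1$ bits, and of one statement of $O(c\ell)$ bits.
\end{proof}

\subsection{Averaging the Menus}

For a fixed $v_{-i}$, the protocols of Lemma \ref{lem-mw} define prices $p_1,\ldots,p_{\ell+1}$ for all the alternatives. Their entries come from separate executions, but properties (A) and (B) tie them together.

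\begin{lemma}\label{lem-shift}
Let $L$ be active and let $b$ be reachable. Then $0\le p_j(a_L)\le h(L)$ for all $j\le\ell+1$, and
\[
p_{j+1}(a_L)\le p_j(b)+w(L,b)\qquad\text{for all }j\le\ell .
\]
\end{lemma}
\begin{proof}
Suppose that $p_j(a_L)<0$. By the first part of Claim \ref{clm-refute}, a uniformly random statement $(q,\varnothing)$ refutes each chain with $U(C)\le p_j(a_L)$ with probability at least $\frac1{n-1}\ge\tau_{j+1}$. This contradicts (B).

Suppose that $p_j(a_L)>h(L)$. The chain $(L)$ has bound $h(L)$, so by (A) some true statement refutes it. This contradicts the second part of the claim. We have proved the first assertion. Applying it to an active leaf labeled $b$ shows that $p_j(b)$ is finite.

Finally, suppose that $p_{j+1}(a_L)>p_j(b)+w(L,b)$. Draw $(q,S)$ from the distribution that (A) provides for $a_L$ at level $j+1$. Then $(q,S\cup\{L\})$ is a true $j$-statement. Let $C$ be any $j$-chain for $b$ with $U(C)\le p_j(b)$. The chain $L\circ C$ is a $(j+1)$-chain for $a_L$, and
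\[
U(L\circ C)\le w(L,b)+p_j(b)<p_{j+1}(a_L).
\]
So $(q,S)$ refutes $L\circ C$ with probability at least $\tau_{j+1}$. By the third part of the claim, $(q,S\cup\{L\})$ refutes $C$ with at least this probability. This contradicts (B) for $b$ at level $j$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-main}]
The players compute $p_1(a),\ldots,p_\ell(a)$ and output $\bar p(a)=\frac1\ell\sum_{j=1}^{\ell}p_j(a)$. If one of the terms is infinite, then $a$ is not reachable, and they output $0$. The cost is $O(n^2c^2\ell^5)$.

Let $L$ be active and let $b$ be reachable. By Lemma \ref{lem-shift}, $0\le\bar p(a_L)\le h(L)$, and
\begin{align*}
\ell\cdot\bar p(a_L)&=p_1(a_L)-p_{\ell+1}(a_L)+\sum_{j=1}^{\ell}p_{j+1}(a_L)\\
&\le h(L)+\sum_{j=1}^{\ell}\big(p_j(b)+w(L,b)\big)=h(L)+\ell\cdot\big(\bar p(b)+w(L,b)\big).\qedhere
\end{align*}
\end{proof}

\subsection{Strict and Approximate Implementability}

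The proposition preserves any amount of slack in the incentive constraints, whether positive or negative. In this subsection the values lie in $[0,1]$. When we consider player $i$, we identify alternatives on which all the valuations in $V_i$ agree. This changes nothing in the proofs above. We say that $f$ is implementable with \emph{margin} $\gamma\in(0,1]$ if it has a truthful mechanism in which every misreport that changes the alternative loses at least $\gamma$.

\begin{corollary}\label{cor-margin}
Let $f$ be any social choice function with values in $[0,1]$.
\begin{enumerate}
\item If $f$ is implementable with margin $\gamma$, then $cc_{IC}(f)=O(n^3\cdot cc^2(f)/\gamma^5)$.
\item If some mechanism for $f$ has regret $\delta\in[0,1]$, then for every $\eps\in(0,1]$ there is a deterministic mechanism for $f$ with regret $\delta+\eps$ that uses $O(n^3\cdot cc^2(f)/\eps^5)$ bits.
\end{enumerate}
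\end{corollary}
\begin{proof}
In the first case put $\delta=-\gamma$ and $\eps=\gamma$. Let $w'(L,b)=w(L,b)+\delta$ for $b\ne a_L$, let $w'(L,a_L)=0$, and let $h'\equiv2$.

Given $v_{-i}$, let $p(a)$ be the infimum of the payments of the types that receive $a$ in the given mechanism. It is finite for reachable $a$, as these payments differ by at most $1$. If $v_i$ receives $a$ and $v_i'$ receives $b\neq a$, then
\[
v_i(a)-p(a)\ge v_i(a)-P_i(v_i,v_{-i})\ge v_i(b)-P_i(v_i',v_{-i})-\delta .
\]
Taking the supremum over $v_i'$ shows that $p$ satisfies (\ref{eq-menu}) for $w'$. After shifting the lowest reachable price to $0$, all reachable prices lie in $[0,2]$. Hence $(w',h')$ is solvable.

Apply Proposition \ref{prop-main} with $\ell=\lceil2/\eps\rceil$. In the resulting mechanism a misreport that changes the alternative gains at most $\delta+\eps$, and any other misreport gains $0$.
\end{proof}

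\section{Exact Payments Without Uniqueness}\label{sec-exact}

We now return to exact truthfulness, with $w$ as defined in (\ref{eq-wh}).

\begin{definition}
A social choice function has \emph{price dimension at most $D$}, where $D\ge1$, if for each player $i$ there is a linear subspace $\mathcal P_i\subseteq\R^{\A}$ of dimension at most $D$ that contains a truthful menu for every $v_{-i}$.
\end{definition}

Every implementable function has price dimension at most $|\A|$. In an auction of $m$ items, the menus that charge a player the sum of the prices of his items form a space of dimension at most $m$.

\begin{theorem}\label{thm-exact}
If $f$ has price dimension at most $D$, then
\[
cc_{IC}(f)=O\big(n^2\cdot D^5\log^2(2D)\cdot cc^2(f)\big).
\]
As a corollary, $cc_{IC}(f)\le poly(n,|\A|)\cdot cc^2(f)$ for every implementable $f$.
\end{theorem}

Finding a truthful menu is a linear feasibility problem in dimension $D$. Braverman, Kol, Moran, and Saxena \cite{bkms} solve such problems with little communication when each constraint is held by one of the parties. Here no player knows whether a constraint applies, since this depends on the types of all the players other than $i$. A single player can only testify that a constraint does \emph{not} apply. The following lemma lets him do so for many constraints in one short message. It is in the spirit of the hypergraph container method \cite{bms,st}.

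\begin{lemma}\label{lem-container}
Let $(R^e)_{e\in E}$ be a finite family of subsets of a set $X$, let $\nu$ be a distribution on $E$, and let $\gamma>0$. Suppose that $t$ independent samples from $\nu$ satisfy
\[
\Pr\big[R^{e_1}\cap\cdots\cap R^{e_t}=\varnothing\big]>t\gamma .
\]
Then a player who holds any $x\in X$ can specify, with $O(t\log(|E|+1))$ bits, a set $F\subseteq E$ such that $\nu(F)\ge\gamma$ and $x\notin R^e$ for all $e\in F$.
\end{lemma}
\begin{proof}
For $S\subseteq E$ write $R^S=\bigcap_{e\in S}R^e$, where $R^\varnothing=X$. We define sets $X=X_0\supseteq X_1\supseteq\cdots\supseteq X_t$. Given $X_r$, let
\[
F(r,S)=\{e\in E\mid X_r\cap R^S\cap R^e=\varnothing\}.
\]
Call $(r,S)$ \emph{heavy} if $|S|<t$ and $\nu(F(r,S))\ge\gamma$. We obtain $X_{r+1}$ from $X_r$ by removing $R^S$ for every heavy pair $(r,S)$.

We claim that $X_t=\varnothing$. Assume otherwise, and draw $e_1,\ldots,e_t$ one at a time. Let $S_s=\{e_1,\ldots,e_s\}$, and let $G_s$ be the event that $X_{t-s}\cap R^{S_s}\ne\varnothing$. By assumption $G_0$ holds. Condition on samples $e_1,\ldots,e_s$ for which $G_s$ holds, where $s<t$, and put $r=t-s-1$. Since $R^{S_s}$ meets $X_{r+1}$, the pair $(r,S_s)$ is not heavy. The event $G_{s+1}$ fails exactly when $e_{s+1}\in F(r,S_s)$, so it fails with probability less than $\gamma$. Hence $G_t$ fails with probability at most $t\gamma$, which contradicts the hypothesis.

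It follows that every $x\in X$ is removed at some stage, so $x\in X_r\cap R^S$ for some heavy pair with $r<t$. The player sends $(r,S)$, and $F=F(r,S)$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-exact}]
Fix a player $i$. We show how the others find a menu in $\mathcal P_i$ that is truthful for $v_{-i}$. Charging player $i$ by this menu gives a truthful mechanism.

A \emph{constraint} is an ordered pair $e=(L,L')$ of leaves that are both active for at least one profile of the other players. Let $E$ be the set of constraints, so $|E|\le4^c$. With each constraint we associate the sets
\[
H^e=\{p\in\mathcal P_i\mid p(a_L)-p(a_{L'})\le w(L,a_{L'})\},\qquad R^e_q=L_q\cap L'_q\quad(q\ne i).
\]
The constraint is \emph{active} if $v_q\in R^e_q$ for all $q\ne i$. A collection of constraints is \emph{feasible} if their sets $H^e$ have a common point. A menu in $\mathcal P_i$ is truthful for $v_{-i}$ exactly when it satisfies all the active constraints, so these are feasible for every $v_{-i}$. In particular:
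\begin{equation}\label{eq-sides}
\text{if $e_1,\ldots,e_t$ are infeasible, then $R^{e_1}_q\cap\cdots\cap R^{e_t}_q=\varnothing$ for some $q\ne i$.}
\end{equation}
Indeed, otherwise some profile would make all of them active.

Let $t$ be the least integer with $t\ge D$ and $(t+1)^D\exp\big(-\frac{t-D}{D+1}\big)\le\frac12$. Then $t=O(D^2\log(2D))$. The next claim is a standard sampling argument for linear programs (see \cite{clarkson}).

\begin{claim}\label{clm-sample}
Let $\nu$ be a distribution on $E$ such that $\Pr_{e\sim\nu}[p\notin H^e]\ge\frac1{D+1}$ for every $p\in\mathcal P_i$. Then $t$ independent samples from $\nu$ are infeasible with probability at least $\frac12$.
\end{claim}
\begin{proof}
For every set of at most $D$ constraints that can all hold with equality in $\mathcal P_i$, fix one point at which they do. Suppose that the samples are feasible. A minimal face of the polyhedron that they define is the full solution set of at most $D$ of the corresponding equations \cite[Theorem 8.4]{schrijver}. Hence there is a set $I$ of at most $D$ sample positions whose fixed point satisfies all $t$ samples. There are at most $(t+1)^D$ choices of $I$. For each choice, the point is independent of the other samples, so it satisfies all of them with probability at most $(1-\frac1{D+1})^{t-D}$. A union bound completes the proof.
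\end{proof}

The players maintain a set of \emph{live} constraints, which is initially $E$. A \emph{conflict} is an infeasible $(D+1)$-tuple of live constraints, with repetitions allowed. As long as there is a conflict, the players do the following.

Let $\nu$ be the distribution of a uniformly random entry of a uniformly random conflict. Every $p\in\mathcal P_i$ violates some entry of every conflict, so Claim \ref{clm-sample} applies to $\nu$. By (\ref{eq-sides}), there is a player $q\ne i$ for whom the sets $R^e_q$ of $t$ samples have an empty intersection with probability at least $\frac1{2(n-1)}$. Everyone can determine the first such player without communication. He applies Lemma \ref{lem-container} with $X=V_q$, $x=v_q$, and $\gamma=\frac1{2nt}$. The constraints in the set $F$ that he specifies stop being live.

When no conflict is left, the players output an agreed point that satisfies all the live constraints.

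\paragraph{Correctness.}
The sets $H^e$ are finitely many convex sets in dimension at most $D$. By Helly's theorem, if there is no conflict then the live constraints are feasible, so the output is defined. A constraint is removed only if $v_q\notin R^e_q$ for some $q$. Thus the active constraints stay live, and the output is truthful for $v_{-i}$.

\paragraph{Communication.}
Initially there are at most $4^{c(D+1)}$ conflicts. In each round, the fraction of the conflicts that contain a member of $F$ is at least $\nu(F)\ge\gamma$. Hence there are $O(cD/\gamma)=O(ncDt)$ rounds, each of $O(tc)$ bits. Running $\pi$ and repeating this protocol for all the players takes $O(n^2Dt^2c^2)$ bits.
\end{proof}

\section{Hardness of Randomized Payment Computation}\label{sec-lower}

A \emph{randomized mechanism} is a protocol in which the players may toss private coins. Each leaf is labeled with an alternative and with arbitrary real payments, and the cost is the depth of the tree. The mechanism has \emph{regret $\delta$} if no type gains more than $\delta$ in expectation by behaving like another type. It is \emph{truthful in expectation} if it has regret $0$. The mechanisms of \cite{dr} for convex domains are of this form, and they use at most $(n+1)\cdot cc(f)$ bits.

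Our constructions have three players. Alice is the only one whose incentives matter. Bob and Charlie hold inputs $y$ and $z$. Unless stated otherwise, each of them has a constant valuation that encodes his input, so he can be charged $0$. For $y,z\in\{0,1\}^N$ we write $\ip$ for the inner product modulo $2$. We will use Forster's theorem \cite{forster}: every real matrix $\Delta$ that satisfies $(-1)^{\ip}\Delta(y,z)>0$ for all $y,z\in\{0,1\}^N$ has rank at least $2^{N/2}$.

\begin{lemma}\label{lem-rank}
Fix a randomized mechanism of cost $B$, two types $v,v'$ of Alice, and two real functions $g,g'$ on the leaves. Let $\Delta(y,z)$ be the expectation of $g$ on the profile $(v,y,z)$ minus the expectation of $g'$ on the profile $(v',y,z)$. If $(-1)^{\ip}\Delta(y,z)\ge\frac1{15}$ for all $y,z\in\{0,1\}^N$, then $B\ge N/2$.
\end{lemma}
\begin{proof}
The coins are private, so the probability of reaching a leaf $L$ is a product $\alpha_L(v)\beta_L(y)\gamma_L(z)$ of numbers in $[0,1]$. Thus
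\[
\Delta(y,z)=\sum_L\big(g(L)\alpha_L(v)-g'(L)\alpha_L(v')\big)\beta_L(y)\gamma_L(z).
\]
This matrix has rank at most $2^B$, and Forster's theorem gives $2^B\ge2^{N/2}$.
\end{proof}

\begin{remark}\label{rem-public}
With public coins one has to bound the payments, since otherwise the coins can guess $y$ and $z$ and the mechanism can scale up the payment when the guess is right. If $|g|,|g'|\le H$, then the lemma holds for public coins with the conclusion $B\ge N/2-\log(30H)$. Indeed, the matrix $(-1)^{\ip}$ has spectral norm $2^{N/2}$, so $|\E_{y,z}[(-1)^{\ip}\beta_L(y)\gamma_L(z)]|\le2^{-N/2}$. Summing over the leaves and averaging over the public coins gives $\frac1{15}\le2H\cdot2^{B-N/2}$.
\end{remark}

\subsection{Truthfulness in Expectation is Exponentially Hard}

\begin{theorem}\label{thm-tie}
For every $N\ge1$ there is an implementable $f$ for three players, with $O(N)$ alternatives and all values in $\{0,1\}$, such that $cc(f)\le\log N+7$, and every randomized mechanism that always outputs $f$ and has regret $\delta\le\frac1{4N+4}$ uses at least $N/2$ bits.
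\end{theorem}
\begin{proof}
The idea is to force the prices to follow the computation of $\ip$ one coordinate at a time. A \emph{state} is a pair $(j,\sigma)\in\{0,\ldots,N\}\times\{0,1\}$, and $j$ is its \emph{layer}. The state is \emph{correct} if $\sigma=y_1z_1\oplus\cdots\oplus y_jz_j$. A \emph{link} is an ordered pair of states whose layers differ by one. It is \emph{on} if its two states are both correct or both incorrect. For a link between layers $j-1$ and $j$, this is determined by $y_j$ and $z_j$.

The alternatives are the states, and one extra alternative $o_e$ for each link $e$. Alice has the following $8N+3$ types. Each has value $1$ for the listed alternatives and value $0$ for the rest.
\begin{center}
\begin{tabular}{lll}
Type & Value $1$ for & Output of $f$\\\hline
$v^e$, for a link $e=(\alpha,\beta)$ & $\alpha$, $\beta$, $o_e$ & $\alpha$ if $e$ is on, and $o_e$ otherwise\\
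$v^{start}$ & $(0,1)$ & $(0,0)$\\
$v^\sigma$, for $\sigma\in\{0,1\}$ & $(N,\sigma)$ & $(N,\sigma)$
\end{tabular}
\end{center}
Bob and Charlie have value $0$ for all of these alternatives. To encode their inputs we add $N$ alternatives that are never chosen, where the $j$'th has value $y_j$ for Bob and $z_j$ for Charlie. To compute $f$, Alice announces her type and the others send one bit each. This takes at most $\log N+7$ bits.

To see that $f$ is implementable, charge Alice $1$ for incorrect states and $0$ for everything else. Every type has non-negative profit, so it suffices to consider deviations to alternatives of value $1$. If $e=(\alpha,\beta)$ is on, then $\alpha$ and $\beta$ have the same price and $o_e$ is not reachable. If $e$ is off, then $v^e$ has the largest possible profit. The state $(0,1)$ is incorrect, so it gives $v^{start}$ a profit of $0$. Each $v^\sigma$ receives the only alternative that she values.

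Now fix a mechanism with regret $\delta$, and fix $y,z$. Let $\sigma=\ip$, and let $\alpha_j$ and $\beta_j$ be the correct and the incorrect state of layer $j$. Consider the sequence of $2N+3$ types
\[
v^\sigma,\ v^{(\alpha_N,\alpha_{N-1})},\ \ldots,\ v^{(\alpha_1,\alpha_0)},\ v^{start},\ v^{(\beta_0,\beta_1)},\ \ldots,\ v^{(\beta_{N-1},\beta_N)},\ v^{1-\sigma}.
\]
All of these links are on. Each type before the last values the alternative of the next type exactly as much as her own, except for $v^{start}$, who values it by $1$ more. Let $\bar P$ denote Alice's expected payment. Adding the $2N+2$ incentive constraints between consecutive types gives
\[
\bar P(v^{1-\sigma},y,z)-\bar P(v^\sigma,y,z)\ge1-(2N+2)\delta\ge\tfrac12 .
\]
The theorem follows from Lemma \ref{lem-rank}, with $\Delta(y,z)=\bar P(v^1,y,z)-\bar P(v^0,y,z)$.
\end{proof}

\subsection{Hardness Persists When the Allocation May Err}

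The previous proof uses every link exactly, and errors in the allocation could accumulate along the sequence. To tolerate errors we need a graph in which either some path has all of its edges on, or every path has most of its edges off. We obtain one from the sum-check protocol of Lund, Fortnow, Karloff, and Nisan \cite{lfkn}. Arithmetizing the inner product in this way is familiar in communication complexity \cite{aw}.

\begin{theorem}\label{thm-err}
For every $d\ge2$ there is an implementable $f$ for three players with $cc(f)=O(d\log d)$, such that every truthful-in-expectation mechanism that outputs $f(v)$ with probability at least $2/3$ on every profile $v$ uses at least $2^{d-1}$ bits.
\end{theorem}
\begin{proof}
Let $N=2^d$, and let $\F$ be a field of characteristic $2$ with $10d\le|\F|<20d$. View $y$ and $z$ as functions on $\{0,1\}^d$, and let $\tilde y,\tilde z\colon\F^d\to\F$ be their multilinear extensions. For $\rho\in\F^j$ define
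\[
\Sigma(\rho)=\sum_{x\in\{0,1\}^{d-j}}\tilde y(\rho,x)\tilde z(\rho,x).
\]
For the empty sequence, $\Sigma(\varnothing)=\ip$.

For $\rho\in\F^j$ and $\lambda\in\F$ we define a directed graph $G(\rho,\lambda)$ with a source and a sink. It does not depend on $y$ or $z$. If $j=d$, it is a single edge labeled $(\rho,\lambda)$. If $j<d$, consider every polynomial $g$ over $\F$ of degree at most $2$ with $g(0)+g(1)=\lambda$. For each such $g$, connect in series fresh copies of $G((\rho,r),g(r))$, one for each $r\in\F$. Then connect the resulting $|\F|^2$ graphs in parallel. Every directed path from the source to the sink has $|\F|^{d-j}$ edges. An edge labeled $(\rho,\lambda)$ is \emph{on} if $\tilde y(\rho)\tilde z(\rho)=\lambda$.

\begin{claim}\label{clm-sumcheck}
If $\lambda=\Sigma(\rho)$, then some source-sink path of $G(\rho,\lambda)$ has all of its edges on. Otherwise, on every source-sink path the fraction of edges that are on is at most $2(d-j)/|\F|$.
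\end{claim}
\begin{proof}
We use downward induction on $j$, where the case $j=d$ is the definition. The polynomial $g^*(r)=\Sigma(\rho,r)$ has degree at most $2$, and $g^*(0)+g^*(1)=\Sigma(\rho)$. If $\lambda=\Sigma(\rho)$, take the branch of $g^*$. Otherwise every branch has $g\ne g^*$, so $g(r)=\Sigma(\rho,r)$ for at most two values of $r$. Their parts make up at most a $2/|\F|$ fraction of the path, and the induction hypothesis bounds the other parts.
\end{proof}

Let $k=|\F|^d$. We form a graph $G$ on two terminals $s_0,s_1$ by placing $G(\varnothing,0)$ from $s_0$ to $s_1$ and $G(\varnothing,1)$ from $s_1$ to $s_0$. Call $G(\varnothing,\ip)$ the \emph{true half} of $G$, and the other one the \emph{false half}. The true half has a source-sink path whose $k$ edges are all on. In the false half, every source-sink path has at most $k/5$ edges that are on.

\begin{claim}\label{clm-potential}
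For every $y,z$ there is a real function $u$ on the vertices of $G$ such that $|u(\beta)-u(\alpha)|\le3$ for every edge $(\alpha,\beta)$, and $u(\beta)-u(\alpha)\ge2$ if the edge is on.
\end{claim}
\begin{proof}
Consider any graph that arises during the construction. Let $k'$ be the length of its source-sink paths, and let $m'$ be the largest number of edges that are on in such a path. We claim that every value of $u(\text{sink})-u(\text{source})$ in $[5m'-3k',3k']$ extends to a function as required on this graph. For a single edge the interval is $[2,3]$ if the edge is on and $[-3,3]$ if it is off. A series composition adds the intervals and a parallel composition intersects them, so this follows by induction. Now choose the difference $2k$ in the true half and $-2k$ in the false half. These choices agree on the terminals.
\end{proof}

We now define $f$. Let $\dist$ be the distance in $G$ when directions are ignored. Each edge $e=(\alpha,\beta)$ has two alternatives, $a_e$ and $o_e$. Each vertex $\omega$ has a base valuation $b_\omega$, given by
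\[
b_\omega(o_e)=-3\dist(\omega,\alpha),\qquad b_\omega(a_e)=\max\{-3\dist(\omega,\alpha),\ 2-3\dist(\omega,\beta)\}.
\]
Note that $b_\alpha(o_e)=b_\alpha(a_e)=0$ and $b_\beta(a_e)=2$, and that $b_\alpha$ and $b_\beta$ differ by at most $3$ on every alternative. For each edge $e=(\alpha,\beta)$ Alice has a type $v^e=b_\alpha+\kappa_e$, which is \emph{located} at $\alpha$. The constants $\kappa_e$ are chosen to make the types non-negative and distinct. They do not affect incentives, and we omit them from all profits. The function $f$ outputs $a_e$ for the type $v^e$ if $e$ is on, and $o_e$ otherwise.

To compute $f$, Alice announces one of the $2|\F|^{3d}$ edges, and the others announce $\tilde y(\rho)$ and $\tilde z(\rho)$ for its label. Thus $cc(f)=O(d\log d)$.

To implement $f$, charge $-u(\alpha)$ to every type located at $\alpha$, where $u$ is given by Claim \ref{clm-potential}. A truthful type located at $\omega$ has profit $u(\omega)$. If she reports $v^e$ for $e=(\alpha,\beta)$, then her profit is either $u(\alpha)-3\dist(\omega,\alpha)$ or, only if $e$ is on, $u(\alpha)+2-3\dist(\omega,\beta)\le u(\beta)-3\dist(\omega,\beta)$. Both are at most $u(\omega)$.

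Finally, fix a mechanism as in the theorem, and fix $y,z$. Every vertex has an outgoing edge, so some type is located at it. By truthfulness, all the types located at $\omega$ have the same expected profit $\bar u(\omega)$. Let $e=(\alpha,\beta)$ be on. A type located at $\beta$ can behave like $v^e$, and she then receives $a_e$ with probability at least $2/3$. Hence
\[
\bar u(\beta)\ge\bar u(\alpha)+\tfrac23\cdot2-\tfrac13\cdot3=\bar u(\alpha)+\tfrac13 .
\]
Sum this inequality along a path of the true half whose edges are all on. We get that $\Delta(y,z)=\bar u(s_1)-\bar u(s_0)$ satisfies $(-1)^{\ip}\Delta(y,z)\ge k/3$. By Lemma \ref{lem-rank}, the mechanism uses at least $N/2$ bits.
\end{proof}

\subsection{Tightness of the Dependence on the Complexity of the Function}

\begin{theorem}\label{thm-tight}
For every $N\ge4$ that is a power of $2$, there are implementable functions $f_1,f_2$ for three players, with two alternatives and values in $[0,2]$, such that:
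\begin{enumerate}
\item $cc(f_1)=O(\log N)$, and every deterministic mechanism for $f_1$ with regret $1/20$ uses $\Omega(\log^2N)$ bits.
\item $f_2$ can be computed with error probability $1/3$ using $O(1)$ bits and public coins. Every randomized mechanism with regret $1/20$ that agrees with $f_2$ with probability at least $2/3$ on every profile uses at least $N/2$ bits.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $\varphi(y,z)$ be a non-constant Boolean function, and fix a cover of its inputs by monochromatic rectangles. There is a single item, which Alice either wins or loses. She has a type $v^R$ for each rectangle $R$ of the cover. Its value is $\kappa_R$ for losing and $\kappa_R+\varphi(R)$ for winning, where $\varphi(R)$ is the color of $R$ and the constants $\kappa_R\in[0,1]$ are distinct. If $(y,z)\notin R$, then $v^R$ wins exactly when $\varphi(R)=1$. If $(y,z)\in R$, the decision is reversed.

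The price $\varphi(y,z)$ for the item implements this function. Indeed, the types whose color equals the price are indifferent, and the other types have $(y,z)\notin R$ and receive what they prefer.

Consider a mechanism with regret $\delta=1/20$ that is correct with probability at least $2/3$. Fix rectangles $R_0,R_1$ of colors $0,1$. Given $y,z$, let $\bar u(R)$ be the expected profit of $v^R$ minus $\kappa_R$. For two rectangles of the same color these numbers differ by at most $\delta$. Let $R$ be a rectangle that contains $(y,z)$. If $\varphi(y,z)=1$, then $v^R$ wins with probability at most $1/3$, and $v^{R_0}$ can behave like $v^R$. Hence
\[
\bar u(R_0)\ge\bar u(R)-\tfrac13-\delta\ge\bar u(R_1)-\tfrac13-2\delta .
\]
If $\varphi(y,z)=0$, then $v^R$ wins with probability at least $2/3$, and in the same way $\bar u(R_1)\ge\bar u(R_0)+\frac23-2\delta$. Therefore $\Delta=\bar u(R_1)-\bar u(R_0)-\frac12$ satisfies $(-1)^{\varphi(y,z)}\Delta(y,z)\ge\frac1{15}$.

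For $f_1$, let $\varphi$ be the disjointness of two subsets of $\{1,\ldots,N\}$ of size $\log N$. It has a cover by $poly(N)$ monochromatic rectangles, and its deterministic communication complexity is $\Omega(\log^2N)$ \cite{razborov} (see also \cite[Chapter 2]{kn}). To compute $f_1$, Alice announces $R$ and the others send one bit each. Given a deterministic mechanism, Bob and Charlie can simulate it for $v^{R_0}$ and for $v^{R_1}$. This reveals $\Delta(y,z)$, and hence $\varphi(y,z)$.

For $f_2$, let $\varphi(y,z)=\ip$ on $N$ bits, and take the cover by singletons. Deciding whether $(y,z)\in R$ amounts to two equality tests, which take $O(1)$ bits with public coins. Alice then announces the color of $R$. The lower bound follows from Lemma \ref{lem-rank}.
\end{proof}

By the first part, the factor $cc^2(f)$ in Theorems \ref{thm-main} and \ref{thm-exact} cannot be improved, even for three players, two alternatives, and $\eps=1/40$. By the second part and Remark \ref{rem-public}, with public coins and bounded payments the cost of incentives is not bounded by any function of the randomized communication complexity of $f$.

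\end{document}
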